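\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\def\eps{\epsilon}
\def\ZZ{\mathbb{Z}}
\def\EE{\mathbb{E}}
\def\Bcal{\mathcal{B}}
\def\Dcal{\mathcal{D}}
\def\Ecal{\mathcal{E}}
\def\Pcal{\mathcal{P}}
\def\Rcal{\mathcal{R}}
\def\Scal{\mathcal{S}}
\def\MM{\mathsf{M}}
\def\NN{\mathsf{N}}
\def\ww{\mathbf{w}}
\def\rr{\mathbf{r}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Triples of sums of two squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count translates of a fixed triple of integers that consist of sums of two squares.
We show that every triple has $x^{1-o(1)}$ such translates up to $x$.
This determines the exponent in a problem of Littlewood, whose qualitative form was solved by Hooley in 1973.
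The same bound holds for any three linear forms subject to natural local conditions.
The proof combines the half-dimensional sieve with a transference argument,
based on the invariance of sums of two squares under multiplication by primes $p\equiv1\pmod 4$.
\end{abstract}
\maketitle

\section{Introduction}

Patterns among sums of two squares have long been studied alongside patterns among primes.
Let $b(n)$ be the indicator function of the sums of two squares.
Freiberg, Kurlberg and Rosenzweig \cite[Conjecture 1.1]{FKR} predict that,
for distinct integers $h_1,\dots,h_k$ with no local obstruction, the sum
\begin{equation}\label{eq:corr}
\sum_{n\le x}b(n+h_1)\cdots b(n+h_k)
\end{equation}
is asymptotic to a positive multiple of $x(\log x)^{-k/2}$.
Upper bounds of this order are known for every $k$ (see \cite{CD,Nowak}).
For pairs, lower bounds of this order go back to Hooley \cite{Hooley3} and Indlekofer \cite{Ind},
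and Cherubini and Fazzari \cite{CF} extended them to norms from imaginary quadratic fields of class number one.

In this paper we take $k=3$, where there is never a local obstruction.
Littlewood asked whether \eqref{eq:corr} is then unbounded,
and Hooley \cite{Hooley2} showed that it is, by means of ternary quadratic forms.
Freiberg \cite[Theorem 4.5]{Freiberg} has given an elementary proof with the lower bound $x^{1/2-\eps}$.
According to \cite[\S1.2]{Freiberg}, the best bound so far is in a preprint of Iyer and Claude,
which we know only from that account. There, two of the three integers are sums of two squares
by an identity, and the third is treated by spectral methods.
Our main result gives the conjectured exponent for every triple.

\begin{theorem}\label{thm1}
Let $h_1,h_2,h_3$ be distinct integers and let $\kappa>0$. For all sufficiently large $x$,
\[
\sum_{n\le x}b(n+h_1)b(n+h_2)b(n+h_3)\ge x\exp\bigl(-(\log x)^\kappa\bigr).
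\]
\end{theorem}

We do not reach the conjectured order $x(\log x)^{-3/2}$.
On the other hand, the proof uses no parametrisation of the solutions, and so it applies to general linear forms.
Let $\Pcal$ be the set of primes $p\equiv3\pmod4$, and let $\Dcal$ be the set of positive integers
all of whose prime factors are $1$ modulo $4$.
We call a finite family of integral forms $L_v(n)=a_vn+b_v$, with $a_v\ge1$, \emph{admissible} if
no two of them are proportional, there is an $n$ with $L_v(n)\equiv1\pmod4$ for all $v$,
and for each $p\in\Pcal$ there is an $n$ with $p\nmid\prod_vL_v(n)$.
The two congruence conditions are clearly necessary in the next theorem.

\begin{theorem}\label{thm2}
Let $L_1,L_2,L_3$ be an admissible family and let $\kappa>0$. For all sufficiently large $x$,
\[
\#\{n\le x:\ L_1(n),L_2(n),L_3(n)\in\Dcal\}\ge x\exp\bigl(-(\log x)^\kappa\bigr).
\]
\end{theorem}

The closest result in method is due to Tao and Ter\"av\"ainen \cite{TT}.
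They find consecutive integers in three approximately multiplicative sets
whose densities add up to more than one. Our set has density zero.
However, it has relative density $1/2$ in the half-dimensional upper bound sieve of level $x^{1/4}$,
and up to this level we can evaluate the fourfold correlations that control additive triples.
The density $1/2$ is borderline for an inclusion--exclusion argument,
and we exclude the extremal case with sieves of level close to $x^{1/2}$.
Majorants with a good constant have been used in a similar way for ternary additive problems (see e.g.~\cite{MMS}).

A second ingredient is a transference principle for a \emph{bounded} family of forms in one variable.
It rests on the identity $T+em=m(T/m+e)$, where $m\in\Dcal$ ranges over many divisors of $T$.
Here we build on the pseudorandom majorants of Green and Tao \cite{GT}
and the densification of Conlon, Fox and Zhao \cite{CFZ}.
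Finally, we select a sparse random set of additive triples and make each of them
a prime multiple of a translate of the given pattern.
This step borrows from the special sets of Heath-Brown \cite{HB}
and from the concentration argument of Tao \cite{Tao}.

Section \ref{S2} contains the arithmetic input and Section \ref{S3} the transference argument.
In Section \ref{S4} we count additive triples, and in Section \ref{S5} we deduce the two theorems.

\section{Sieve considerations}\label{S2}

In Sections \ref{S2}--\ref{S4} we fix an admissible family $(L_v)_{v\in V}$ which is \emph{reduced},
meaning that $4\mid a_v$, $b_v\equiv1\pmod 4$ and $(a_v,b_v)=1$. The elements of $V$ are called vertices.
We fix $\kappa\in(0,1/2]$ and let $x\to\infty$.
Implied constants may depend on all fixed parameters, unless we say otherwise. Put
\[
y=(\log x)^{\kappa/4},\qquad W=\prod_{p\in\Pcal,\ p\le\log y}p=y^{1/2+o(1)},\qquad
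\Scal=\{p\equiv1\ (\mathrm{mod}\ 4):\ \sqrt y<p\le y\}.
\]

\subsection{A multiplicative action}

We begin by finding many integers $r$ for which all the numbers $r+db_v/a_v$ factor conveniently.

\begin{lemma}\label{lem:smooth}
Fix $B>0$. For large $x$ there are positive integers $u,d\ll1$ and $e_v\le\sqrt y$, with $a_v\mid d$,
and a set $\Rcal$ of at least $(\log x)^B$ integers $r\le y^u$, such that
\[
r+db_v/a_v=e_vm_v(r)\qquad(r\in\Rcal,\ v\in V).
\]
Here $m_v(r)$ is a product of $u$ primes from $\Scal$, and its class modulo $dW$ does not depend on $r$.
\end{lemma}

\begin{proof}
Let $u$ be a large constant and $Y=y^{3u/4}$. Consider the integers $ep_1\cdots p_u\le Y$ with
$e\le y^{1/16}$ and $p_i\in\Scal$. If $p_1,\dots,p_{u-1}$ lie in $[y^{3/4},y^{3/4+1/(16u)}]$, then
$Y/(ep_1\cdots p_{u-1})$ lies in $[y^{5/8},y^{3/4}]$. So there are
$\gg Y/(ep_1\cdots p_{u-1}\log y)$ choices of $p_u$.
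Each integer arises at most $u!$ times, and on summing we find $\gg Y$ such integers.

Let $a=\prod_va_v$. We apply Szemer\'edi's theorem \cite{Sz} in blocks of bounded length.
This shows that, for some $d'\ll1$, our set contains $\gg Y$ progressions
$\{r+d'j:|j|\le a\max_v|b_v|\}$. Take $d=ad'$.
Fixing the numbers $e_v$ and the classes of $m_v(r)$ modulo $dW$ leaves $\gg Yy^{-3|V|/2}$ values of $r$,
which is enough if $u$ is large.
\end{proof}

All elements of $\Rcal$ are congruent modulo $dW$. Fix $r_0\in\Rcal$,
and fix $n_0$ such that every $L_v(n_0)$ is coprime to $W$. Let $K=\varphi(dW)\lceil y\rceil$ and
\[
G=\Bigl\{\sigma=\prod_{p\in\Scal}p^{k_p}:\ K\le k_p<2K,\ \sigma\equiv1\ (\mathrm{mod}\ dW)\Bigr\}.
\]
We make $G$ into an abelian group by adding exponents modulo $K$. Its elements are at most $\exp(y^3)$.
The group acts on the first coordinate of
\[
\Omega=G\times\{t\in(x,2x]:\ t\equiv dn_0-r_0\ (\mathrm{mod}\ dW)\}.
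\]
Let $\rho_v(r)\in G$ have the same exponents modulo $K$ as the fraction $m_v(r_0)/m_v(r)$.
For a word $\ww=(w_1,\dots,w_k)\in V^k$ and $\rr\in\Rcal^k$, put $\rho_\ww(\rr)=\prod_i\rho_{w_i}(r_i)$.

If $v\ne v'$, then $m_v(r)/m_{v'}(r)$ is a non-constant fractional linear function of $r$,
and its exponents are bounded. Hence $r\mapsto\rho_v(r)/\rho_{v'}(r)$ is injective.
For distinct words of equal length and any $\sigma\in G$ we deduce
\begin{equation}\label{eq:inj}
\mathbb{P}_\rr\bigl(\rho_\ww(\rr)=\sigma\rho_{\ww'}(\rr)\bigr)\le|\Rcal|^{-1}.
\end{equation}

We say that $\rho_\ww(\rr)\sigma$ \emph{overflows} if it differs from the ordinary product
of $\sigma$ and the corresponding fractions.
For given $\rr$ and words of bounded length, this happens for a proportion $O(1/y)$ of $\sigma\in G$.
Indeed, only $O(1)$ exponents change, each by $O(1)$,
and each $k_p$ is equidistributed on a subgroup of $\ZZ/K\ZZ$ containing $\varphi(dW)$.

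For $\omega=(\sigma,t)\in\Omega$ and $r\in\Rcal$, define
\[
n(\omega,r)=\frac{\sigma t+r}{d},\qquad
U_v(\omega)=\frac{a_v}{d}\Bigl(\frac{\sigma t}{m_v(r_0)}+e_v\Bigr).
\]
Then $n(\omega,r)$ is an integer congruent to $n_0$ modulo $W$. Unless $\rho_v(r)\sigma$ overflows, we have
\begin{equation}\label{eq:key}
L_v(n(\omega,r))=m_v(r)\,U_v(\rho_v(r)\omega).
\end{equation}
Since $(m_v(r_0),d)=1$, the case $r=r_0$ shows that $U_v(\omega)$ is an integer,
congruent to $1$ modulo $4$ and coprime to $a_vW$.
It has no prime factor in $\Scal$, because $e_v\le\sqrt y$.
So, for fixed $\sigma$, it runs through a reduced residue class modulo
\begin{equation}\label{eq:q}
q=a_vW\sigma/m_v(r_0)=x^{o(1)}
\end{equation}
in an interval with endpoints $Y+O(y)$ and $2Y+O(y)$, where $Y=x^{1+o(1)}$.
The primes of $\Pcal$ that divide $q$ are exactly those that divide $W$.

\subsection{Sieve weights}

Let $c_L=2^{-1/2}\prod_{p\in\Pcal}(1-p^{-2})^{-1/2}$ be the Landau--Ramanujan constant, and put
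\[
\Delta=\frac{W}{c_L\varphi(W)\sqrt{\log x}},\qquad
\Pi(z)=\prod_{p\in\Pcal,\ \log y<p<z}\Bigl(1-\frac1p\Bigr),\qquad z_0=\exp\sqrt{\log x}.
\]
Mertens' theorem and the value $L(1,\chi_4)=\pi/4$ give, for fixed $\theta>0$,
\begin{equation}\label{eq:mertens}
2(e^\gamma/\pi)^{1/2}\,\Pi(x^\theta)\sim\theta^{-1/2}\Delta .
\end{equation}

Let $S_0(U)$ be the indicator of the integers with no prime factor in $\Pcal\cap(\log y,z_0)$.
A \emph{weight of level $\theta$} is a function
\[
\Lambda(U)=c+\Delta^{-1}S_0(U)\sum_{k\mid U}\xi_k ,
\]
where $c,\xi_k\ll1$, and $\xi_k$ is supported on squarefree $k\le x^\theta$ composed of primes in $\Pcal\cap[z_0,\infty)$.
Its \emph{mean} is $[\Lambda]=c+\Delta^{-1}\Pi(z_0)\sum_k\xi_k/k$, and we require that $[\Lambda]\ll1$.

\begin{lemma}\label{lem:corr}
Fix $J$, and let $B$ be large in terms of $J$.
Let $\Lambda_1,\dots,\Lambda_j$, with $j\le J$, be weights whose levels have a fixed sum less than $1$.
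Let $v_1,\dots,v_j\in V$, and let $\ww_1,\dots,\ww_j$ be distinct words of a common length at most $J$. Then
\[
\EE_{\omega,\rr}\prod_{i\le j}\Lambda_i\bigl(U_{v_i}(\rho_{\ww_i}(\rr)\omega)\bigr)=\prod_{i\le j}[\Lambda_i]+o(1).
\]
The terms in which an overflow occurs contribute $o(1)$.
\end{lemma}

\begin{proof}
By multilinearity we may drop the constant terms. Fix $\sigma$ and $\rr$.
The $i$th argument has the form $a_{v_i}(\tau_it+e_{v_i})/d$, where $\tau_i$ is composed of primes from $\Scal$.
A prime $p\in\Pcal$ with $p>\log y$ divides it for exactly one class of $t$ modulo $p$.
The classes for $i$ and $i'$ coincide only if $p$ divides $\tau_ie_{v_{i'}}-\tau_{i'}e_{v_i}$.
Let $\Xi$ be the product of these differences over $i<i'$.

If $\Xi=0$, then $\tau_i=\tau_{i'}$ for some $i\ne i'$. By \eqref{eq:inj} this has probability $O((\log x)^{-B})$.
The average over $t$ is always $\ll\Delta^{-j}\sum1/\mathrm{lcm}(k_1,\dots,k_j)\ll(\log x)^{j+2^j}$,
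so these terms are negligible.

Suppose that $\Xi\ne0$, and expand the divisor sums.
Each factor of $\Xi$ is less than $z_0$ in absolute value, so only pairwise coprime $k_1,\dots,k_j$ occur.
For each such tuple, $t$ runs over a progression whose length exceeds a fixed power of $x$.
The fundamental lemma of the sieve \cite[Chapter 6]{FI} then accounts for the factors $S_0$
with a relative error smaller than any power of $1/\log x$.
Removing the coprimality conditions costs $(\log x)^{O(1)}/z_0$.
So the average over $t$ is $\mathfrak S\prod_i[\Lambda_i]+o(1)$, where
\[
\mathfrak S=\prod_{p\in\Pcal,\ \log y<p<z_0}\Bigl(1-\frac{\varpi(p)}p\Bigr)\Bigl(1-\frac1p\Bigr)^{-j}
=\exp O\Bigl(\frac1{\log y}+\sum_{p\in\Pcal,\ p\mid\Xi,\ p>\log y}\frac1p\Bigr)
\]
and $\varpi(p)$ is the number of classes removed.

If there is no overflow, then each $\tau_i/\tau_{i'}$ is a fraction of height $y^{O(1)}$.
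The last sum then has $O(\log y/\log\log y)$ terms, and $\mathfrak S=1+o(1)$.
In every case $\log|\Xi|\ll y^3$, so $\mathfrak S\ll(\log y)^{O(1)}$.
Overflows have probability $O(1/y)$, and the lemma follows.
\end{proof}

We need two results of Iwaniec. The first is the half-dimensional sieve
(\cite{Iw}; see also \cite[Chapters 11 and 14]{FI}).
Consider the primes of $\Pcal$ in an interval $[z',z)$, a level $D$, and a fixed $s=\log D/\log z\in[1,2]$.
There are upper and lower bound sieves with coefficients $|\xi_k^\pm|\le1$, supported on $k\le D$, such that, as $D\to\infty$,
\[
\pm\sum_k\frac{\xi_k^\pm}{k}\le\pm\bigl(\Phi^\pm(s)+o(1)\bigr)\prod_{p\in\Pcal\cap[z',z)}\Bigl(1-\frac1p\Bigr),
\]
where
\[
\Phi^+(s)=2\Bigl(\frac{e^\gamma}{\pi s}\Bigr)^{1/2},\qquad
\Phi^-(s)=\Bigl(\frac{e^\gamma}{\pi s}\Bigr)^{1/2}\int_1^s\frac{dt}{\sqrt{t(t-1)}}.
\]
The second is \cite[Corollary 1]{Iw}. If $4\mid q$, $(l,q)=1$, $l\equiv1\pmod4$ and $\log q=o(\log Y)$, then uniformly
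\begin{equation}\label{eq:iw}
\sum_{U\le Y,\ U\equiv l\ (q)}b(U)\sim\frac{2c_L}{q}\prod_{p\in\Pcal,\ p\mid q}\Bigl(1+\frac1p\Bigr)\frac{Y}{\sqrt{\log Y}}.
\end{equation}

Part (iii) of the next lemma uses the treatment of two large primes of $\Pcal$ from \cite{Ind} and \cite[\S3]{CF}.

\begin{lemma}\label{lem:weights}
Let $\eps>0$ be sufficiently small, fix $J$, and put $f=(\frac12-\eps)\Delta^{-1}\mathbf 1_{\Dcal}$.
For large $x$ there are weights $\mu,\mu',\lambda,\nu$ and a function $E\ge0$ such that the following hold
on the values of each $U_v$.
\begin{enumerate}
\item[(i)] $\EE_\omega f(U_v(\omega))=\frac12-\eps+o(1)$.
\item[(ii)] $f\le\mu$ and $f\le\mu'$. The weight $\mu$ has level $(1-\eps)/4$ and mean $1$,
and $\mu'$ has level $(1-\eps)/2$ and mean $0.71$.
\item[(iii)] $\lambda\le f+E$. The weight $\lambda$ has level $(1-\eps)/2$ and mean $c_1\sqrt\eps$, and
$\EE_\omega E(U_v(\omega))\le c_2\eps^{3/2}$. Here $c_1,c_2>0$ are absolute.
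\item[(iv)] $\nu\ge\frac12$, and $\nu$ has level $\eps/(2J)$ and mean $1$.
Each of $f,\mu,\mu',|\lambda|,E$ is at most $C_0\nu$, where $C_0$ depends only on $\eps$ and $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\sigma$ and apply \eqref{eq:iw} with the modulus \eqref{eq:q}.
Since $2c_L^2\prod_{p\mid W}(1-p^{-2})\to1$, the sums of two squares have density $(1+o(1))\Delta$ among the values of $U_v$.
Those outside $\Dcal$ have the form $p^2U'$ with $p\in\Pcal$, $p>\log y$ and $b(U')=1$.
Their density is $o(\Delta)$, by \eqref{eq:iw} for $p\le\log x$ and trivially for larger $p$. This proves (i).

Let $\eta>0$ be small in terms of $\eps$ and $J$.
Let $\psi^\pm(U)$ be the upper and lower bound divisor sums of the fundamental lemma,
for the primes in $\Pcal\cap[z_0,x^\eta)$ and divisors up to $x^{\sqrt\eta}$.
The weights $\Delta^{-1}S_0\psi^\pm$ have mean $(1+O(e^{-1/\sqrt\eta}))\Pi(x^\eta)/\Delta$,
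with an absolute implied constant.
Let $\beta^+$ be the half-dimensional upper bound sum for $\Pcal\cap[x^\eta,x^\theta)$, with $D=x^\theta$.
The weight $(\frac12-\eps)\Delta^{-1}S_0\psi^+\beta^+$ majorises $f$. By \eqref{eq:mertens}, its mean is at most
\[
(\tfrac12-\eps)\,\theta^{-1/2}\bigl(1+O(e^{-1/\sqrt\eta})\bigr)+o(1).
\]
This is less than $1$ for $\theta=\frac14-\frac\eps2$, and less than $0.71$ for $\theta=\frac12-\eps$.
Adding non-negative constants gives $\mu$ and $\mu'$.

Now let $\beta^\pm$ be the half-dimensional sums for $\Pcal\cap[x^\eta,x^{1/2-2\eps})$, with $D=x^{1/2-\eps}$.
Let $S$ be the indicator of the integers with no prime factor in $\Pcal$ below $x^{1/2-2\eps}$.
As in the vector sieve \cite{BF}, on integers coprime to $W$ we have
\[
S\ge S_0\bigl(\psi^+\beta^--(\psi^+-\psi^-)\beta^+\bigr).
\]
Here $s\ge1+2\eps$, so $\Phi^-(s)\gg\sqrt\eps$ with an absolute constant.
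We multiply the right-hand side by $(\frac12-\eps)\Delta^{-1}$ and subtract a non-negative constant to obtain $\lambda$.
We put $E=(\frac12-\eps)\Delta^{-1}(S-\mathbf 1_\Dcal)$.

A value $U$ is $1$ modulo $4$, so it has an even number of prime factors in $\Pcal$.
Therefore $E(U)\ne0$ implies that $U=kp_1p_2$, with $k\in\Dcal$, $k\le x^{5\eps}$ and
$x^{1/2-2\eps}\le p_1\le x^{1/2+\eps}$.
We apply the Brun--Titchmarsh inequality to $p_2$. With absolute constants, the density of such $U$ is
\[
\ll\frac{q}{\varphi(q)\log x}\sum_{p_1}\frac1{p_1}\sum_{(k,q)=1}\frac1k
\ll\frac{\eps W}{\varphi(W)\log x}\prod_{p\le x^{5\eps},\ p\equiv1\ (4)}\Bigl(1-\frac1p\Bigr)^{-1}\ll\eps^{3/2}\Delta .
\]
This proves (iii).

Finally, take $\nu=\frac12+c\Delta^{-1}S_0(2\psi^+-\psi^-)$, where $c\asymp\sqrt\eta$ is chosen so that $[\nu]=1$.
Both $\psi^+$ and $\psi^+-\psi^-$ are non-negative, and $|\beta^\pm(U)|\le2^{2/\eta}$. This gives (iv).
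\end{proof}

\section{Transference}\label{S3}

Here we show that functions dominated by $\nu$ obey two inequalities that are elementary for bounded functions.
It is essential that the constants do not depend on $V$.

Write $\nu_v=\nu\circ U_v$. A real function $F$ on $\Omega$, attached to a vertex $v$, is \emph{$C$-tame} if $|F|\le C\nu_v$.
It is \emph{tame} if this holds with $C\ll1$. Bounded functions are tame, since $\nu\ge\frac12$.
A ($C$-tame) \emph{monomial} of degree $j$ is a product
\[
Z(\omega,r)=\prod_{i\le j}F_i(\rho_{v_i}(r)\omega)
\]
of ($C$-tame) functions attached to \emph{distinct} vertices $v_i$.
We write $Z=F_1\cdots F_j$ and $\langle Z\rangle=\EE_{\omega,r}Z(\omega,r)$.
By Lemma \ref{lem:corr}, $\langle|Z|\rangle\le C^j+o(1)$.

We fix a bound $j_0$ for the degrees of the monomials in the statements below.
We take $J$ so large, in terms of $j_0$ alone, that Lemma \ref{lem:corr} covers every product met in the proofs.

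The first lemma is an inequality of generalised von Neumann type.
The changes of base point in its proof resemble those used to find subgraphs of the hypercube in \cite{Conlon}.

\begin{lemma}\label{lem:gvn}
Let $Z,Z'$ be tame monomials which do not involve the vertex $v$. Then
\[
\EE_{\omega,r,r'}\,(\nu_v(\omega)-1)\,Z(\rho_v(r)^{-1}\omega,r)\,Z'(\rho_v(r')^{-1}\omega,r')=o(1).
\]
\end{lemma}

\begin{proof}
Replace $\omega$ by $\rho_v(r)\rho_v(r')\omega$. The average takes the form
$\EE_{\omega,\rr}\prod_\ww F_\ww(\rho_\ww(\rr)\omega)$, with distinct words and tame factors.
The factor $\nu_v-1$ has the word $(v,v)$. The others have words $(c,v)$ or $(v,c)$ with $c\ne v$.

Given any average of this form, choose a position $i$ and a letter $c$.
After the substitution $\omega\mapsto\rho_c(r_i)^{-1}\omega$, the factors with $w_i=c$ do not depend on $r_i$.
We bound them by their majorants and apply the Cauchy--Schwarz inequality,
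weighted by the product of these majorants, which has mean $1+o(1)$.
This replaces $r_i$ by two variables $r_i,r_i'$. We then substitute $\omega\mapsto\rho_c(r_i)\rho_c(r_i')\omega$.
So the square of the old average is at most a constant times a new average of the same form, obtained as follows.
\begin{itemize}
\item A factor with $w_i=c$ is replaced by its majorant, and this letter becomes the pair $(c,c)$.
\item Any other factor appears twice, and the letter $w_i$ becomes $(w_i,c)$ and $(c,w_i)$ respectively.
\end{itemize}
The new words are again distinct.

We now go through the letters $c\ne v$ of the original words, one stage for each.
In stage $c$ we perform the above step, with the letter $c$, at every position that exists when the stage begins.
At that time the words of the copies of $\nu_v-1$ contain only $v$ and the letters of earlier stages.
So these copies are never replaced by majorants.
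If a factor of $Z$ or $Z'$ has the letter $c$, then all its copies keep that letter,
and they are replaced by majorants in stage $c$.

After a number of steps bounded in terms of $j_0$, we are left with majorants
and at least one copy of $\nu_v-1$. Since $[\nu-1]=0$, Lemma \ref{lem:corr} shows that this average is $o(1)$.
\end{proof}

Next we replace a family of tame functions, which may occur twice, by bounded functions.

\begin{lemma}\label{lem:model}
Let $I$ be a fixed finite set, and for $i\in I$ let $F_i$ be a $C$-tame function at a vertex $v(i)$.
Let $\pi$ be a symmetric probability measure on the pairs $(i,j)$ with $v(i)\ne v(j)$.
Let $Z_{ij}=Z_{ji}$ be $C$-tame monomials of a common degree, involving neither $v(i)$ nor $v(j)$.
For each $\delta>0$ and large $x$ there are functions $F_i'$ at $v(i)$, bounded in terms of $\delta,C,j_0$ only, such that
\[
\Bigl|\sum_{i,j}\pi(i,j)\bigl\langle(F_iF_j-F_i'F_j')Z_{ij}\bigr\rangle\Bigr|\le\delta .
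\]
\end{lemma}

\begin{proof}
By scaling we may take $C=1$. Give $I\times\Omega$ the product of the marginal of $\pi$ and the uniform measure,
and regard $F=(F_i)$ and $\nu=(\nu_{v(i)})$ as functions on this space. Define a self-adjoint operator $\MM$ by
\[
(\phi,\MM\phi')=\sum_{i,j}\pi(i,j)\langle\phi_i\phi_j'Z_{ij}\rangle .
\]
Define $\MM^+$ in the same way, with each factor of $Z_{ij}$ replaced by its majorant.
Lemmas \ref{lem:corr} and \ref{lem:gvn} give, for tame $\phi$,
\begin{equation}\label{eq:mom}
\int\nu\,(\MM^+\nu-1)^2=o(1),\qquad\int(\nu-1)(\MM\phi)^2=o(1).
\end{equation}

Let $\chi$ be the indicator of $\{\MM^+\nu\le2\}$ and put $\NN=\frac14\chi\MM\chi$.
Then $|\NN F|\le\frac12$. Since $\nu\ge\frac12$, the operator $\NN$ has norm at most $1$ on $L^\infty$,
so its spectrum lies in $[-1,1]$.
The first estimate in \eqref{eq:mom} implies that $\int(1-\chi)\nu(\MM^+\nu)^2=o(1)$.
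Hence, for tame $\phi$ and $\phi'$,
\[
(\phi,\MM\phi')=4(\phi,\NN\phi')+o(1),\qquad\int(\nu-1)(\NN\phi)^2=o(1).
\]
By the Cauchy--Schwarz inequality with weight $\nu$, it follows that
\begin{equation}\label{eq:dens}
(F,\NN\phi)^2\le\|\NN\phi\|_2^2+o(1).
\end{equation}

Let $k$ be a large constant and put $F'=F-(1-\NN^2)^kF$, so that $|F'|\le2^k$. We have
\[
(F,\NN F)-(F',\NN F')=(F,Q(\NN)F),\qquad Q(z)=z(1-z^2)^k\bigl(2-(1-z^2)^k\bigr).
\]
Since $Q(0)=0$, we can apply \eqref{eq:dens} twice, obtaining
\[
(F,Q(\NN)F)^4\le(F,Q(\NN)^2F)^2+o(1)\le\|Q(\NN)^2F\|_2^2+o(1).
\]
The last norm is at most $\|\NN F\|_2\max_{|z|\le1}|Q(z)^2/z|\le2/\sqrt k$. We finish by choosing $k$ in terms of $\delta$.
\end{proof}

Our first application is a Cauchy--Schwarz inequality without diagonal terms.

\begin{lemma}\label{lem:cs}
Let $Z$ be a $1$-tame monomial, possibly empty, and let $Z^+$ be the product of the majorants of its factors.
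Let $Y_1,\dots,Y_N$ be $C$-tame monomials of a common positive degree.
Suppose that $Z,Y_1,\dots,Y_N$ have pairwise disjoint sets of vertices.
If $N$ is large in terms of $\delta,C,j_0$, then for large $x$
\[
\Bigl(\frac1N\sum_i\langle ZY_i\rangle\Bigr)^2\le\frac1{N(N-1)}\sum_{i\ne j}\langle Z^+Y_iY_j\rangle+\delta .
\]
\end{lemma}

\begin{proof}
Let $\tau$ be the average on the left. Put $Y_{i,0}=Y_i$, and let $Y_{i,1}$ be a monomial on the same vertices
whose factors are the constants $-\tau,1,\dots,1$. Put $Z_{00}=Z_{11}=Z^+$ and $Z_{01}=Z_{10}=Z$.
As $\langle Z^+\rangle=1+o(1)$, it is enough to prove that
\begin{equation}\label{eq:psd}
\frac1{N(N-1)}\sum_{i\ne j}\ \sum_{s,s'\in\{0,1\}}\langle Z_{ss'}Y_{i,s}Y_{j,s'}\rangle\ge-\frac\delta2 .
\end{equation}
We apply Lemma \ref{lem:model} to the first factors of all the $Y_{i,s}$, then to the second factors, and so on.
With a total error of at most $\delta/4$, this replaces the $Y_{i,s}$ by monomials $Y'_{i,s}$
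which are bounded independently of $N$.
Including the terms $i=j$ now costs $O(1/N)$. With $T_s=\sum_iY'_{i,s}$, the complete sum is
$\langle Z^+(T_0^2+T_1^2)+2ZT_0T_1\rangle$. This is non-negative because $|Z|\le Z^+$, and \eqref{eq:psd} follows.
\end{proof}

The second application concerns trilinear forms.

\begin{lemma}\label{lem:cut}
For all $\delta,C>0$ there is $\delta'>0$ with the following property.
Let $V$ be the disjoint union of $V_1,V_2,V_3$. Let $c$ be a real function on $V_1\times V_2\times V_3$ with $\sum|c|\le2$,
such that any two entries of a triple in its support determine the third. Suppose that
\[
\Bigl|\sum c(v_1,v_2,v_3)X_{v_1}X_{v_2}X_{v_3}\Bigr|\le\delta'\qquad\text{for all }X\in[-1,1]^V.
\]
Then $|\sum c(v_1,v_2,v_3)\langle F_{v_1}F_{v_2}F_{v_3}\rangle|\le\delta$ for $C$-tame functions $F_v$ and large $x$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:model} with $I=V_1\cup V_2$, with $\pi$ proportional to $|c|$,
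and with $Z_{v_1v_2}=\mathrm{sgn}(c)F_{v_3}$. Then apply it in the same way with $I=V_2\cup V_3$.
At a cost of $\delta/2$, all the functions become bounded by some $C'=C'(\delta,C)$.
For each $(\omega,r)$, the hypothesis now bounds the sum by $C'^3\delta'$.
\end{proof}

\section{Additive triples}\label{S4}

In this section we suppose that $V$ contains three disjoint \emph{rows},
each consisting of distinct vertices indexed by the integers $|k|\le3H^3$.
If $v$ is the $k$th vertex of row $i$, we write $f_i(k)$ for the function $f\circ U_v$ at $v$.
We define $\mu_i(k)$, $\mu_i'(k)$, $\lambda_i(k)$ and $E_i(k)$ in the same way, and put $\bar f_i=\mu_i-f_i$.
Thus $0\le f_i,\bar f_i\le\mu_i$.

\begin{proposition}\label{prop:triples}
There are absolute choices of $\eps,J,H$ and $c_0>0$ such that, for large $x$,
\[
\frac1{H^5}\sum_{1\le k\le H^2}\ \sum_{1\le l\le H^3}\langle f_1(k)f_2(l)f_3(k+l)\rangle\ge c_0 .
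\]
\end{proposition}

We use independent uniform integer variables
\[
s\in[1,H],\qquad k,k_1,k_2,\ldots\in[1,H^2],\qquad l\in[1,H^3].
\]
We consider monomials whose factors are indexed by linear forms in these variables,
the forms within each row being distinct.
The symbol $\EE Z$ now denotes the average of $\langle Z\rangle$ over the variables.
We omit the choices for which two vertices coincide, which have probability $O(1/H)$.
The degrees will be bounded in terms of $\eps$ alone, and this determines $j_0$, $J$ and $C_0$.

We write $X\lesssim Y$ if $\limsup_{x\to\infty}(X-Y)$ is at most a quantity which does not depend on the family $(L_v)$
and tends to $0$ as $H\to\infty$. We write $X\approx Y$ if also $Y\lesssim X$.
Shifting a variable by a constant, or $k$ or $l$ by $s$ or $2s$, or $l$ by $k$, changes an average by $O(1/H)$.

\begin{lemma}\label{lem:remove}
Let $j=2$ and $\Lambda=\mu$, or let $j=1$ and $\Lambda\in\{\mu,\mu',\lambda\}$.
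Let $\ell$ be a non-zero linear form and $Z$ a tame monomial as above.
Suppose that the forms in $Z$ can be divided into $j$ classes, none of which has $\ell$ in its linear span. Then
\[
\EE\,\Lambda_i(\ell)Z\approx[\Lambda]\,\EE Z .
\]
\end{lemma}

\begin{proof}
Put $g=\Lambda-[\Lambda]$. For $m\le j$, choose an integer vector $\xi_m$
on which the forms of the $m$th class vanish and $\ell$ does not.
Fix $\delta>0$, and let $N$ be large as in Lemma \ref{lem:cs}.

We average $\EE\,g_i(\ell)Z$ over the shifts of the variables by $n\xi_1$, $1\le n\le N$.
The factors that do not move form one monomial, and those that move form monomials $Y_1,\dots,Y_N$.
Their sets of vertices are pairwise disjoint with probability $1-O(1/H)$.
By Lemma \ref{lem:cs} and Jensen's inequality, $(\EE\,g_i(\ell)Z)^2$ is at most a constant times
a mean of new averages, plus $O(\delta)+O_N(1/H)$.
In each new average $g$ occurs twice, and all factors of the first class have been replaced by $\nu$.

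If $j=2$, we treat each new average in the same way, using the shifts $nN'\xi_2$.
Here $N'$ is a constant, large in terms of $N$, so that the shifted copies remain disjoint.
This replaces all remaining factors of the second class by $\nu$.

In both cases we arrive at products of $2^j$ copies of $g$ and some copies of $\nu$, at distinct vertices.
The levels add up to at most $1-\eps/2$, and $[g]=0$. So these products have mean $o(1)$ by Lemma \ref{lem:corr}.
As $\delta$ was arbitrary, the lemma follows.
\end{proof}

In particular, a factor $f_1(k_i)$ or $\bar f_1(k_i)$ whose variable occurs nowhere else can be dropped
when we bound a non-negative average from above.

\begin{proof}[Proof of Proposition \ref{prop:triples}]
Take $\eps\le0.01$ and $N=\lceil1/\eps\rceil$, and put
\[
T=\EE f_1(k)f_2(l)f_3(k+l),\qquad T'=\EE f_1(k)\bar f_2(l)\bar f_3(k+l),\qquad\Theta=T+T'.
\]
We first show that $T'$ is small if $T$ is, and then that $\Theta$ cannot be small.

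\emph{Step 1: an upper bound for $T'$.}
Let $Z$ be a product of factors $f_1(k_i)$ or $\bar f_1(k_i)$.
We expand $\bar f_2\bar f_3$ and apply Lemma \ref{lem:remove}, noting that $k$, $l$ and $k+l$ are pairwise linearly independent.
After a shift of $l$, this gives
\begin{equation}\label{eq:ie}
\EE Zf_1(k)\bigl(1-f_2(l)-f_3(l)\bigr)\approx\EE Zf_1(k)\bar f_2(l)\bar f_3(k+l)-\EE Zf_1(k)f_2(l)f_3(k+l).
\end{equation}
The two averages on the right are non-negative, and they are $\lesssim T'$ and $\lesssim T$ respectively.

Let $Z_j=\prod_{i\le j}\bar f_1(k_i)$. Since $\bar f_1\le\mu_1-\lambda_1+E_1$,
Lemmas \ref{lem:weights} and \ref{lem:remove} give
\[
\EE Z_{j+1}\lesssim(1-c_1\sqrt\eps)\,\EE Z_j+c_2\eps^{3/2}.
\]
Hence $\EE Z_N\lesssim c_3\eps$, with $c_3$ absolute.

Put $D_j=\EE Z_j(1-f_2(l)-f_3(l))$. Then $D_0\approx2\eps$, while $f\le\mu$ gives $D_N\gtrsim-\EE Z_N$.
By Lemma \ref{lem:remove}, the difference $D_j-D_{j+1}$ is $\approx$ the left-hand side of \eqref{eq:ie} with $Z=Z_j$.
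So it is $\approx T'-T$ for $j=0$, and $\gtrsim-T$ for every $j$. Summing over $j<N$, we obtain
\begin{equation}\label{eq:step1}
T'\lesssim(2+c_3)\eps+NT .
\end{equation}

\emph{Step 2: differences in the first row are almost periods in the second.}
For $t=s$ or $t=2s$, we claim that
\begin{equation}\label{eq:per1}
\EE f_1(k)f_1(k+t)f_2(l)\bar f_2(l+t)\lesssim\Theta .
\end{equation}
Lemma \ref{lem:remove}, with the classes $\{k,l\}$ and $\{k+t,l+t\}$, lets us insert the factor $\mu_3(k+l+t)$.
We split it as $f_3+\bar f_3$.
In the term with $f_3$, we bound $f_1(k)$ and $\bar f_2(l+t)$ by $\mu$.
Neither $k$ nor $l+t$ lies in the span of $\{k+t,l,k+l+t\}$, so Lemma \ref{lem:remove} removes these two weights in turn.
What remains is $\approx T$.
In the term with $\bar f_3$, we remove $f_1(k+t)$ and $f_2(l)$ in the same way, and what remains is $\approx T'$.
This proves \eqref{eq:per1}.

We also have
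\begin{equation}\label{eq:per2}
\EE f_1(k)f_1(k+s)f_2(l)\bar f_2(l+2s)\lesssim2\Theta .
\end{equation}
To see this, insert $\mu_2(l+s)$, using the classes $\{k,l\}$ and $\{k+s,l+2s\}$, and split it as $f_2+\bar f_2$.
In the first term remove $f_2(l)$, using the classes $\{k,l+s\}$ and $\{k+s,l+2s\}$.
In the second remove $\bar f_2(l+2s)$, using $\{k,l\}$ and $\{k+s,l+s\}$.
Each term is then bounded by \eqref{eq:per1}.

\emph{Step 3: a lower bound for $\Theta$.}
Let $Y_j=\prod_{i\le j}f_1(k_i)$ and $M_j=\EE Y_jf_2(l)\bar f_2(l+2s)$. We multiply the inequality
\[
\prod_{i=0}^2\bigl(\mu_1(k+is)-f_1(k+is)\bigr)+\prod_{i=0}^2f_1(k+is)\ge0
\]
by $Y_jf_2(l)\bar f_2(l+2s)$, expand and average. The terms with all three factors $f_1(k+is)$ cancel.
Each $\mu_1(k+is)$ can be removed by Lemma \ref{lem:remove}:
we put one of the other two forms $k+i's$ in a class with $l$, and the remaining one in a class with $l+2s$.
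By \eqref{eq:per1} and \eqref{eq:per2}, we obtain $3M_{j+1}\lesssim M_j+5\Theta$. As $M_0\lesssim1$, it follows that
\begin{equation}\label{eq:upper}
M_8\lesssim3^{-8}+\tfrac52\Theta .
\end{equation}

In the other direction, $\bar f_2\ge\mu_2-\mu_2'$ gives $M_8\gtrsim0.29\,\EE Y_8f_2(l)$.
By \eqref{eq:ie} with $Z=Y_7$, and by $f_3\le\mu_3'$, we have
\[
\EE Y_8f_2(l)\gtrsim\EE Y_8-\EE Y_8f_3(l)-\Theta\gtrsim0.29\,\EE Y_8-\Theta .
\]
Lemma \ref{lem:cs}, applied to many independent copies of $Y_j$, gives $\EE Y_{2j}\gtrsim(\EE Y_j)^2$.
Hence $\EE Y_8\gtrsim0.49^8$. Comparing with \eqref{eq:upper}, we find
\[
3\Theta\gtrsim0.29^2\cdot0.49^8-3^{-8}>1.2\cdot10^{-4}.
\]
Together with \eqref{eq:step1}, this gives $(N+1)T\gtrsim4\cdot10^{-5}-(2+c_3)\eps$.
We now fix $\eps$ small and then $H$ large.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{S5}

In \S\ref{S5.1} we build the set $V$ and select a sparse family of triples in it.
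In \S\ref{S5.2} we attach linear forms to the vertices and complete the proofs.

\subsection{Preliminary results}\label{S5.1}

Let $L_i(n)=a_in+b_i$, $i=1,2,3$, be admissible.
We restrict $n$ to a suitable class modulo $4$, and divide each form by the greatest common divisor of its coefficients.
This divisor lies in $\Dcal$ by admissibility, so we may assume that the family is reduced.

For $P=(P_1,P_2)\in\ZZ^2$ put $\phi_i(P)=a_iP_1+b_iP_2$. Any two of these three values determine $P$.
Let $\xi_i=(-b_i,a_i)$, so that $\phi_i(\xi_j)=0$ exactly when $i=j$.
Put $\xi=\phi_3(\xi_1)\xi_2$ and $\xi'=\phi_3(\xi_2)\xi_1$. There are non-zero integers $g_1,g_2,g_3$ such that
\begin{equation}\label{eq:rows}
(\phi_1,\phi_2,\phi_3)(k\xi+l\xi')=(g_1k,\ g_2l,\ g_3(k+l)).
\end{equation}

Let $H$ be as in Proposition \ref{prop:triples}. Let $M$ be large, and let $N$ be large in terms of $M$, $H$ and the forms. Define
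\begin{align*}
\Bcal&=\{Nm_1\xi_1+N^2m_2\xi_2+N^3m_3\xi_3:\ 1\le m_1,m_2,m_3\le M\},\\
\Ecal&=\{P+k\xi+l\xi':\ P\in\Bcal,\ 1\le k\le H^2,\ 1\le l\le H^3\},\\
V_i&=\{\phi_i(P)+g_ik:\ P\in\Bcal,\ |k|\le3H^3\},
\end{align*}
and let $V$ be the disjoint union of $V_1,V_2,V_3$. Each $P\in\Bcal$ gives three rows in $V$.

The map $\phi_i$ takes at most $M^2$ values on $\Bcal$, so $|V|\le21M^2H^3$.
The second coordinates of the points of $\Bcal$ are $M^3$ distinct multiples of $N$,
and $\xi'$ has non-zero second coordinate.
Hence $|\Ecal|=M^3H^5$, and at most $H^2$ points of $\Ecal$ share a second coordinate.

\begin{lemma}\label{lem:sparse}
Let $\delta'>0$, and let $M$ be large in terms of $\delta'$.
There is a set $\Ecal^*\subseteq\Ecal$ whose points have distinct second coordinates,
and a probability measure $\pi$ supported on $\Ecal^*$, such that for all $X\in[-1,1]^V$
\[
\Bigl|\sum_{P\in\Ecal}\bigl(\pi(P)-|\Ecal|^{-1}\bigr)X_{\phi_1(P)}X_{\phi_2(P)}X_{\phi_3(P)}\Bigr|\le\delta'.
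\]
\end{lemma}

\begin{proof}
Partition $\Ecal$ according to the second coordinate. From each class choose one point, uniformly and independently,
and give it the total mass of its class under the uniform measure. Each mass is at most $(MH)^{-3}$.
For fixed $X$, Hoeffding's inequality bounds the probability of failure by $2\exp(-\delta'^2M^3H^3/2)$.
By multilinearity we need only consider $X\in\{\pm1\}^V$.
There are at most $2^{21M^2H^3}$ such $X$, so a suitable choice exists when $M$ is large.
\end{proof}

\subsection{Conclusion of the proofs}\label{S5.2}

\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume that $\kappa\le1/2$. Take the constants of Proposition \ref{prop:triples}.
Let $\delta'$ be given by Lemma \ref{lem:cut} for $\delta=c_0/2$ and $C=C_0$,
and choose $V,\Ecal^*,\pi$ by Lemma \ref{lem:sparse}.

Let $R$ exceed $|V|$, the $a_i$, and $|P_2|$ for all $P\in\Ecal$.
We also take $R$ so large that some prime of $\Pcal$ below $R$ divides none of the numbers $a_ib_j-a_jb_i$, $i\ne j$.
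By \cite[Theorem 1.2]{GT}, every set of primes of positive relative density contains arbitrarily long arithmetic progressions.
So there is a progression $p_0+Aj$, $|j|\le R$, of distinct primes congruent to $1$ modulo $4$.
Then $4\mid A$. Every $p\in\Pcal$ up to $R$ also divides $A$, since otherwise it would divide one of the terms.

To a vertex $v\in V_i$ we attach the form
\[
\widetilde L_v(n)=a_in+b_ip_0+Av .
\]
This family is admissible, for the following reasons. All its values are $1$ modulo $4$.
For $p\in\Pcal$ with $p\le R$, we have $\widetilde L_v(p_0n)\equiv p_0L_i(n)\pmod p$.
This gives the local condition at $p$, and shows that forms from different sets $V_i$ are not proportional.
Forms from the same $V_i$ are clearly not proportional.
Finally, a prime $p>R$ excludes at most $|V|<p$ residue classes.

The primes $p_P=p_0+AP_2$, for $P\in\Ecal^*$, are distinct, and
\begin{equation}\label{eq:dilate}
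\widetilde L_{\phi_i(P)}(n)=p_P\,L_i\Bigl(\frac{n+AP_1}{p_P}\Bigr)\qquad(i=1,2,3).
\end{equation}
Let $Q$ be their product. Choose $n_1$ such that $p_P\mid n_1+AP_1$ for all $P\in\Ecal^*$.
We divide each form $\widetilde L_v(Qn+n_1)$ by the greatest common divisor of its coefficients, which lies in $\Dcal$.
This gives a reduced admissible family, to which we apply Sections \ref{S2}--\ref{S4}. Write $f_v=f\circ U_v$.

By \eqref{eq:rows} and Proposition \ref{prop:triples}, applied to each point of $\Bcal$, we have
\[
\frac1{|\Ecal|}\sum_{P\in\Ecal}\langle f_{\phi_1(P)}f_{\phi_2(P)}f_{\phi_3(P)}\rangle\ge c_0 .
\]
By Lemmas \ref{lem:sparse} and \ref{lem:cut}, the same average with respect to $\pi$ is at least $c_0/2$.
So some $P\in\Ecal^*$ satisfies
\[
\langle f_{\phi_1(P)}f_{\phi_2(P)}f_{\phi_3(P)}\rangle\ge c_0/2 .
\]
Since $f\le C_0\nu$, overflows contribute $o(1)$ here, by Lemma \ref{lem:corr}.
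We can therefore fix $\sigma$ and $r$, with no overflow, such that the product is non-zero for
$\gg\Delta^3x/W\gg x(\log x)^{-2}$ values of $t$.

For each such $t$, put $\omega=(\sigma,t)$ and $n'=(Qn(\omega,r)+n_1+AP_1)/p_P$.
By \eqref{eq:key} and \eqref{eq:dilate}, the numbers $L_1(n'),L_2(n'),L_3(n')$ all lie in $\Dcal$.
The integers $n'$ are distinct, positive and at most $x'=x\exp(2y^3)$.
Since $y^3=(\log x)^{3\kappa/4}$, their number exceeds $x'\exp(-(\log x')^\kappa)$ for large $x$.
Every large real number occurs as $x'$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Hooley's theorem \cite{Hooley2}, there is an integer $n_*$ such that the three numbers $n_*+h_i$
are positive sums of two squares. We use it only to meet the local conditions at $2$ and $3$.
Write $n_*+h_i=q_ib_i$, where $q_i$ is a product of powers of $2$ and $3$, and $(b_i,6)=1$.
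Both $q_i$ and $b_i$ are sums of two squares, so $b_i\equiv1\pmod4$.

Put $q=12q_1q_2q_3$ and $L_i(n)=(qn+n_*+h_i)/q_i$. These forms are pairwise non-proportional,
and their values are $1$ modulo $4$ and coprime to $3$.
A prime $p\ge7$ excludes at most three residue classes. So the family is admissible.
If $L_i(n)\in\Dcal$, then $qn+n_*+h_i=q_iL_i(n)$ is a sum of two squares.
The result now follows from Theorem \ref{thm2}, applied with $\kappa/2$ in place of $\kappa$.
\end{proof}

\end{document}
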